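# A single-exponential bound for the multiplicity of isolated roots of sparse systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an isolated torus root of a square system with $N$ monomials and arbitrary coefficients has multiplicity at most $2^{O(N\log N)}$. The previous general bound, due to Gabrielov (1995), was $2^{\Theta(N^2)}$, and there are examples with multiplicity $2^{N-1}/N$. The theorem follows from a multiplicity estimate for foliations of $\mathbb C^k$ with leaves of any dimension: data of degree $d$ give isolated multiplicities at most $(16(k+1)^{15}d)^k$. This has the optimal exponent of $d$ and is single exponential in $k$. We also extend Binyamini's multiplicity cycles from Pfaffian to general foliations.

## 1. Introduction

### 1.1. Sparse systems

Let $f_1,\dots,f_n$ be Laurent polynomials in $n$ variables which together involve $N=n+m+1$ monomials. For polynomials with generic coefficients, Herrero, Jeronimo and Sabia [HJS] computed the multiplicity of every isolated root, and the roots in the torus $(\mathbb C^*)^n$ are then simple. For special coefficients, torus roots can be highly multiple, and formulas based on Newton polyhedra give only lower bounds.

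Let $M(n,m)$ be the largest multiplicity of an isolated torus root, over all supports and all coefficients. The following was known.

* Gabrielov [G1] proved $M(n,m)\le 2^{\binom N2}(n+1)^N$. This is still the general bound quoted in [BDF, Mo]. His method, in the form given in [B2] and applied to the Gale dual system, gives $2^{\binom m2}(m+1)^{O(m)}N^m$.
* The theorem of Gabrielov and Khovanskii [GK] gives $N^{O_n(N)}$ for fixed $n$. The logarithm of their bound grows at least like $n^2N\log n$, so it gives no improvement when $n\ge\sqrt N$.
* Bihan, Dickenstein and Forsgård [BDF] proved $M(n,m)\ge\binom{n+m}{m}$, with equality for $m=1$. Under Newton nondegeneracy hypotheses at the root they proved the upper bound $(n+m)^n$, and they expect $\binom{n+m}{m}$ to be the maximum in that case.
* Polynomial bounds are known for some special plane systems [KS, Mo].

Thus the logarithm of the largest multiplicity attainable with $N$ monomials was known only to lie between constant multiples of $N$ and $N^2$. We remove the quadratic term.

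**Theorem A.** For all $n,m\ge1$,
$$M(n,m)\ \le\ \bigl(16(m+1)^{15}(n+m)\bigr)^m\ \le\ (m+1)^{20m}\binom{n+m}{m}.$$

So the largest multiplicity attainable with $N$ monomials, in any number of variables, lies between $2^{N-1}/N$ and $N^{20N}$. In the range $n\ge m^{1+\epsilon}$, the theorem determines $\log M(n,m)$ up to a factor depending only on $\epsilon$. Applied to the functions $x_i\,\partial f/\partial x_i$, it bounds by $N^{20N}$ the Milnor number of any isolated critical point in the torus of an $N$-nomial $f$.

### 1.2. Foliations

Fix $1\le q\le k$ and $d\ge1$. Consider on $\mathbb C^k$:

* commuting rational vector fields $\xi_1,\dots,\xi_q$;
* closed rational 1-forms $\omega_1,\dots,\omega_q$;
* a nonzero polynomial $h$ of degree at most $d$, such that all $h\xi_i$ and $h\omega_i$ have polynomial coefficients of degree at most $d$.

Let $X_0$ be the set where $h\neq0$ and the $\xi_i$ are linearly independent. For $x\in X_0$, let $\mathcal L_x$ be the germ of the leaf through $x$. Let $F=(F_1,\dots,F_q)$ be the germ with $dF_i=\omega_i$ and $F(x)=0$. Put
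$$\mu(x)=\dim_{\mathbb C}\mathcal O_{\mathcal L_x,x}/(F_1,\dots,F_q).$$
For example, if $\omega_i=dP_i$ for polynomials $P_i$ vanishing at $x$, then $\mu(x)$ is the intersection multiplicity of $\{P=0\}$ with the leaf.

**Theorem B.**

1. If $x\in X_0$ and $\mu(x)<\infty$, then $\mu(x)\le\bigl(16(k+1)^{15}d\bigr)^k$.
2. There are effective algebraic cycles $\Gamma^0,\dots,\Gamma^k$ in $\mathbb C^k$, with $\Gamma^j$ of codimension $j$ and degree at most $\bigl(64(k+1)^{15}\bigr)^k d^{\,j}$, such that
$$\mu(x)\le\sum_{j=0}^k\operatorname{mult}_x\Gamma^j$$
at every $x\in X_0$ where $\mu(x)$ is finite.

The example $F=(x_1^{d+1},\dots,x_k^{d+1})$ shows that the exponent of $d$ in (1) is optimal.

For $q=1$, bounds of order $d^k$ are due to Nesterenko [N] and, with a single-exponential constant, to Binyamini [B1], building on [G2]. For general $q$, the estimate of [GK] has order $d^{2k}$, and its constant is $\exp\Theta(k^3\log k)$ when $q$ is proportional to $k$. Binyamini [B2] proved estimates of the form (2) for Pfaffian foliations of codimension $c$, with a factor $2^{\binom c2}$, and raised the question for general foliations. Part (2) answers it for isolated complete intersections at regular points of the foliation.

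Several questions remain open. We do not remove the factor $\log N$ from the exponent. We do not obtain a polynomial bound for fixed $n$, as asked in [KS], or improve the bounds on the number of real roots. Theorem B also assumes that the fields commute everywhere, whereas [GK] allows a single integral manifold of a non-integrable distribution.

### 1.3. Method

The multiplicity is the topological degree of a transcendental map $\Psi$ on a small sphere. After a generic perturbation, we show that $\Psi$ is homotopic there to $d\Psi(v)$. Here $v$ is the gradient of $|x|^2$ for a metric in which the vectors of $\ker d\Psi$ are very long.

The new map is essentially algebraic. The key point is that the metric can be built from polynomially many Thom–Boardman ideals, each of polynomial degree. Bézout's theorem is then applied to the whole construction at once. This avoids the repeated doubling of degrees that produces $2^{\binom N2}$.

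The idea of reading the multiplicity from a generic polynomial perturbation comes from [G2, GK]. Section 3 uses Boardman's Jacobian extensions and a weak form of his codimension formula [Bo], which we reprove. Section 6 uses Milnor's curve selection argument [Mi] and is modelled on Kashiwara's index formula [K].

### 1.4. Standard facts

We use resolution of singularities, generic smoothness, and the curve selection lemma for semianalytic sets. We also use the following facts [C, F, Mi].

* **(F1)** The multiplicity of an isolated zero of a holomorphic map $\mathbb C^k\to\mathbb C^k$ is its topological degree on a small sphere.
* **(F2)** The degrees of the irreducible components of an intersection of two affine varieties sum to at most the product of their degrees.
* **(F3)** A sequence of effective algebraic $k$-cycles of bounded degree in affine space has a subsequence converging, as currents, to an effective algebraic $k$-cycle. The supports converge on compact sets. The intersection number with a real disc of complementary dimension, whose boundary avoids the limit, is eventually that of the limit. Multiplicity at a point is upper semicontinuous under such limits.
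* **(F4)** The dilations of an effective cycle about a point converge to its tangent cone. This is an effective cycle whose degree is the multiplicity at that point.

Throughout, $K=k+1$, and Hermitian products are linear in the first variable.

## 2. Theorem B implies Theorem A

This step is Gale duality [BS, BDF]. Write $f_i=\sum_{j=0}^{n+m}c_{ij}x^{a_j}$. We may assume that $a_0=0$ and that the root is $(1,\dots,1)$. Put $x=e^u$ and $z_j=e^{a_j\cdot u}$, so that
$$f_i=\sum_{j\ge1}c_{ij}(z_j-1).$$
Since the root is isolated, the $a_j$ span $\mathbb C^n$ and the matrix $(c_{ij})_{j\ge1}$ has rank $n$.

Let $b_1,\dots,b_m\in\mathbb C^{n+m}$ be a basis of the linear relations among $a_1,\dots,a_{n+m}$. The map $u\mapsto z$ identifies $(\mathbb C^n,0)$ with the germ defined by $\sum_j b_{lj}\log z_j=0$ for $1\le l\le m$.

Parametrize the affine space $\{\sum_j c_{ij}(z_j-1)=0,\ 1\le i\le n\}$ by affine functions $z_j=\ell_j(y)$, where $y\in\mathbb C^m$ and $\ell_j(0)=1$. The local algebra of the root is the quotient by both sets of equations. It is therefore
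$$\mathbb C\{y\}/(F_1,\dots,F_m),\qquad F_l=\sum_j b_{lj}\log\ell_j .$$

Apply Theorem B(1) with $k=q=m$, $\xi_l=\partial/\partial y_l$, $h=\prod_j\ell_j$ and $d=n+m$. This gives the first inequality of Theorem A. The second follows from $(n+m)^m\le m^m\binom{n+m}{m}$ and $16m\le(m+1)^5$. ∎

The argument applies unchanged to complex exponents.

## 3. Few polynomials of low degree detect the kernel

For a holomorphic germ $f:(\mathbb C^q,0)\to(\mathbb C^q,0)$, put $jf=(\partial^\alpha f)_{1\le|\alpha|\le K}$. Let $J$ be the vector space in which $jf$ takes its values.

**Proposition 1.** There are a closed algebraic set $B\subset J$ of codimension greater than $k$, and at most $K^3$ vector-valued polynomial maps $G_\tau$ on $J$ of degree at most $K^3$, with the following property. If $jf(0)\notin B$ and $0\ne\zeta\in\ker df(0)$, then for some $\tau$,
$$G_\tau(jf(0))=0\qquad\text{and}\qquad d(G_\tau\circ jf)_0(\zeta)\ne0 .$$

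The number of components of $G_\tau$ will play no role.

*Proof.* **Step 1: symbols.** A *symbol* is a sequence $\tau=(r_1,\dots,r_s)$ with $s\ge1$ and $q\ge r_1\ge\dots\ge r_s\ge1$. Divide it into maximal runs of equal entries. Let $\ell_b$ be the length of the $b$-th run. Let $e_b$ be the drop from its value to the next value, where the last run drops to $0$. Define the *weight*
$$W(\tau)=\prod_b(1+\ell_be_b)\ \ge\ s+1 .$$

The pairs $(\ell_b,e_b)$ determine $\tau$. Separating the terms with $\ell e\le 2$ gives
$$\sum_{\ell,e\ge1}(1+\ell e)^{-3}\le\frac18+\frac2{27}+\Bigl(\sum_{i\ge1}i^{-3}\Bigr)^2-\frac54<\frac12 .$$
Summing over the number of runs, we get $\sum_\tau W(\tau)^{-3}<1$. Hence at most $K^3$ symbols have weight at most $K$.

To a symbol $\tau$ attach finite sets $\mathcal G_0\subset\dots\subset\mathcal G_s$ of polynomials in the derivatives of an indeterminate map $f$. Put $\mathcal G_0=\emptyset$. Obtain $\mathcal G_j$ from $\mathcal G_{j-1}$ by adjoining all minors of size $q-r_j+1$ of the Jacobian matrix of $f_1,\dots,f_q$ and the elements of $\mathcal G_{j-1}$. The elements of $\mathcal G_j$ involve derivatives of orders between $1$ and $j$.

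For $W(\tau)\le K$, let $G_\tau$ be the tuple of all elements of $\mathcal G_s$ of degree at most $K^3$. Since $s\le k$, this is a polynomial map on $J$.

**Step 2: the symbol of a germ.** Given a germ $f$, let $I_j$ be the ideal of germs generated by the $f_i$ and by the elements of $\mathcal G_j$ evaluated on $f$. Call these its *listed generators*.

Say that $\tau$ is an *initial symbol* of $f$ if, for each $j\le s$, the differentials at $0$ of the listed generators of $I_{j-1}$ have rank $q-r_j$. Then every $I_j$ lies in the maximal ideal $\mathfrak m$. Call $\tau$ *complete* if $I_s=\mathfrak m$.

An initial symbol that is not complete extends by one entry, namely the corank of $I_s$. Since $W\ge s+1$, a germ with $\ker df(0)\ne0$ has either a complete symbol of weight at most $K$ or an initial symbol of weight greater than $K$.

Let $\tau$ be an initial symbol of $f$. Choose local coordinates $y_1,\dots,y_q$ such that, for each $j$, the $y_c$ with $c>r_j$ are among the listed generators of $I_{j-1}$. For any generating set $\mathcal S$ of $I_{j-1}$, we claim that
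$$I_j=I_{j-1}+\bigl(\partial g/\partial y_c:\ g\in\mathcal S,\ c\le r_j\bigr).\tag{1}$$

By the Leibniz rule the right side does not depend on $\mathcal S$, so we may take the listed generators. The coefficients of
$$dg\wedge dy_{r_j+1}\wedge\dots\wedge dy_q\tag{2}$$
in the original coordinates are, up to sign, minors belonging to $\mathcal G_j$. They generate the same ideal as its coefficients in the coordinates $y$, which are the $\partial g/\partial y_c$ with $c\le r_j$. This gives one inclusion. Conversely, a minor of size $q-r_j+1$ in the coordinates $y$ uses some column $c\le r_j$. This proves (1).

**Step 3: large weight has large codimension.** Suppose that $f$ has an initial symbol $\tau$ with $W(\tau)>K$. By (1),
$$\partial_{y_{c_s}}\cdots\partial_{y_{c_1}}f(0)=0\qquad(0\le c_j\le r_j),$$
where $\partial_{y_0}$ denotes the identity. Put $y_0=1$. The monomials $y_{c_1}\cdots y_{c_s}$ form a set closed under division. The remaining monomials therefore generate a monomial ideal containing every $f_i$.

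This ideal has colength at least $W(\tau)$. Indeed, for the $b$-th run, with value $r$, choose either $1$ or a power $y_c^i$ with $r-e_b<c\le r$ and $1\le i\le\ell_b$. The products of these choices are $W(\tau)$ distinct monomials of the above form.

Enlarge the ideal to a monomial ideal of colength exactly $K+1$. Let $\mathcal A$ be the quotient algebra and $\mathfrak n$ its maximal ideal, so that $\dim\mathfrak n=K$ and $\mathfrak n^{K+1}=0$. We have obtained a surjective homomorphism $\varphi:\mathcal O_{\mathbb C^q,0}\to\mathcal A$ with $\varphi(f_i)=0$ for all $i$. There are finitely many possibilities for $\mathcal A$. Fix one.

The surjections $\varphi$ form an open subset of $\mathfrak n^q$, of dimension $qK$. For each of them, the equations $\varphi(f_i)=0$ are $qK$ independent linear conditions on $jf(0)$. So the variety of pairs $(\varphi,jf(0))$ has dimension $\dim J$.

The substitutions $y_c\mapsto u_cy_c$, with $u_c\in\mathcal A^\times$, are automorphisms of $\mathcal A$. They form a group of dimension $\sum_c\dim(y_c\mathcal A)\ge K$. This group acts freely on the surjections and preserves their kernels. Thus every nonempty fibre of the projection $(\varphi,jf(0))\mapsto jf(0)$ has dimension at least $K$, and its image has codimension at least $K$. Let $B$ be the union of the closures of these images.

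**Step 4: degrees.** Now suppose that $jf(0)\notin B$ and $\ker df(0)\neq0$. Then $f$ has a complete symbol $\tau$ of weight at most $K$. We construct small generating sets of the ideals $I_j$, choosing the coordinates $y_c$ among them as we go.

Count each $f_i$ as having degree $1$, and note that differentiation does not raise the degree of a polynomial in the derivatives of $f$. At the start of a run, let $\beta$ bound both the degree of every current generator and the sum of the degrees of the coordinates chosen so far. Initially we may take $\beta=q$.

By (1), each step of the run only requires adjoining the coefficients of the forms (2), for the current generators $g$. This raises the maximal degree by at most $\beta$. After a run of length $\ell$, all generators have degree at most $(1+\ell)\beta$. We then choose $e$ new coordinates among them, where $e$ is the drop. So $\beta$ may be replaced by
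$$\beta+e(1+\ell)\beta\le(1+\ell e)^2\beta .$$

It follows that $I_s=\mathfrak m$ is generated by the $f_i$ and by elements of $\mathcal G_s$ of degree at most $qW(\tau)^2\le K^3$. Hence $G_\tau\circ jf$ vanishes at $0$, and its differential is injective on $\ker df(0)$. ∎

We also need a form of Thom's condition. No bound on the complexity of the following partition is required.

**Lemma 2.** There is a finite partition of $J$ into smooth irreducible locally closed subvarieties $Y$, with $B$ a union of pieces, having the following property. Let $G$ run over all scalar components of all the $G_\tau$. Suppose that $a_\nu\to a\in Y$, and that complex numbers $c_{G,\nu}$ satisfy
$$\sum_Gc_{G,\nu}\,dG(a_\nu)\to\lambda,\qquad c_{G,\nu}\,G(a_\nu)\to0\ \text{ for every }G.$$
Then $\lambda$ vanishes on $T_aY$.

*Proof.* Choose a proper birational map $\pi:\widetilde J\to J$, with $\widetilde J$ smooth, such that the zeros of all nonzero $G\circ\pi$ lie in a simple normal crossing divisor. Stratify $\widetilde J$ according to which components of this divisor pass through a point.

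Lift $a_\nu$ to $z_\nu$, and pass to a subsequence with $z_\nu\to z$. A vector tangent at $z$ to the stratum $V\ni z$ extends to a local vector field $u$ tangent to the divisor. Then $u(G\circ\pi)=O(|G\circ\pi|)$ for every $G$. The hypotheses give $\lambda(d\pi(T_zV))=0$.

It therefore suffices to arrange that $d\pi(T_zV)\supset T_aY$ whenever $z\in V$ and $\pi(z)=a\in Y$. Given an irreducible subvariety $Y$, partition each $V\cap\pi^{-1}(Y)$ into smooth pieces. By generic smoothness, the required inclusion holds over a dense open subset of $Y$. Noetherian induction, starting from $B$ and $J\setminus B$, gives the partition. ∎

## 4. A universal cycle

The constructions of this section depend only on $k$ and $q$.

Let $S$ be the vector space with $\mathbb C^q$-valued coordinates
$$\sigma_\alpha\quad(1\le|\alpha|\le K+1),\qquad\sigma_{l,\alpha}\quad(q<l\le k,\ 0\le|\alpha|\le K),$$
where $\alpha\in\mathbb N^q$. They will stand for $\xi^\alpha F$ and $\xi_l\xi^\alpha F$. For $l\le q$, put $\sigma_{l,\alpha}=\sigma_{\alpha+\mathbf e_l}$, where $\mathbf e_l$ is the $l$-th basis vector.

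For $\sigma\in S$, define a point $a=a(\sigma)\in J$ and linear maps $\Pi_\sigma:\mathbb C^k\to J$ and $A_\sigma:\mathbb C^k\to\mathbb C^k$ by
$$a=(\sigma_\alpha)_{1\le|\alpha|\le K},\qquad
\Pi_\sigma v=\Bigl(\sum_{l=1}^k v_l\sigma_{l,\alpha}\Bigr)_{1\le|\alpha|\le K},$$
$$A_\sigma v=\Bigl(\sum_{l=1}^k v_l\sigma_{l,0},\ v_{q+1},\dots,v_k\Bigr).$$
Put $R_\tau=dG_\tau(a)\circ\Pi_\sigma$. Applying Proposition 1 to the polynomial map with derivatives $\sigma_\alpha$ at $0$ gives
$$a\notin B,\quad 0\ne\zeta\in\ker A_\sigma\quad\Longrightarrow\quad G_\tau(a)=0\ \text{ and }\ R_\tau\zeta\ne0\ \text{ for some }\tau.\tag{3}$$

For $\eta>0$, define a positive definite Hermitian form on $\mathbb C^k$, depending on $\sigma$, by
$$g_\eta(u,v)=\langle u,v\rangle+\sum_\tau\frac{\langle R_\tau u,R_\tau v\rangle}{|G_\tau(a)|^2+\eta}.$$
Let $\mathcal E=S\times(\mathbb C^k)^*$. For $(\sigma,\theta)\in\mathcal E$, let $v$ be the vector with $g_\eta(\cdot,v)=\theta$, and put
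$$w_\eta(\sigma,\theta)=A_\sigma v\in\mathbb C^k .$$

After multiplication by $\prod_\tau(|G_\tau(a)|^2+\eta)$, the entries of $g_\eta$ are polynomials of degree at most $2K^6$ in the real coordinates of $\sigma$. By Cramer's rule, $w_\eta$ is a positive function times a real polynomial map $\widetilde w_\eta$, with
$$\deg\widetilde w_\eta\le 2(k-1)K^6+2\le2K^7.\tag{4}$$

Let $\Lambda^\circ\subset\mathcal E$ be the set of $(\sigma,\theta)$ for which there is a nonzero pair $(\lambda,t)\in J^*\times\mathbb C$ with
$$\lambda|_{T_aY}=0,\qquad\lambda\circ\Pi_\sigma=t\theta,\tag{5}$$
where $Y$ is the piece containing $a$. This set is constructible. Let $\Lambda$ be its closure, a complex algebraic set.

The set $\Lambda^\circ$ contains all points with $\theta=0$. It also contains all points with $a\in B$, because the conormal space of $Y$ then has dimension greater than $k$.

**Lemma 3.** On any compact subset of $\mathcal E\setminus\Lambda$, the map $w_\eta$ has no zeros for all sufficiently small $\eta$.

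*Proof.* Otherwise there are $\eta_\nu\to0$ and $(\sigma_\nu,\theta_\nu)\to(\sigma,\theta)\notin\Lambda$ whose vectors $v_\nu$ satisfy $A_{\sigma_\nu}v_\nu=0$. Since $\theta\ne0$, we may assume that $v_\nu\neq0$ and that $v_\nu/|v_\nu|\to\zeta\in\ker A_\sigma$.

Put $\gamma_\nu=g_{\eta_\nu}(v_\nu,v_\nu)$. By (3), $\gamma_\nu/|v_\nu|^2\to\infty$. On the other hand, $\gamma_\nu=\theta_\nu(v_\nu)\le|\theta_\nu||v_\nu|$. Therefore
$$|v_\nu|^2\le\gamma_\nu\le|\theta_\nu|^2\,\frac{|v_\nu|^2}{\gamma_\nu}\longrightarrow0 .$$

The equation defining $v_\nu$ reads
$$\theta_\nu=\langle\cdot,v_\nu\rangle+\lambda_\nu\circ\Pi_{\sigma_\nu},\qquad
\lambda_\nu=\sum_\tau\frac{\langle dG_\tau(a_\nu)(\cdot),R_\tau v_\nu\rangle}{|G_\tau(a_\nu)|^2+\eta_\nu}.$$
So $\lambda_\nu=\sum_Gc_{G,\nu}\,dG(a_\nu)$, where for a component $G$ of $G_\tau$,
$$|c_{G,\nu}G(a_\nu)|\le\frac{|R_\tau v_\nu|\,|G_\tau(a_\nu)|}{|G_\tau(a_\nu)|^2+\eta_\nu}\le\sqrt{\gamma_\nu}\longrightarrow0 .$$

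Divide $(\lambda_\nu,1)$ by its norm, which is at least $1$, and take a subsequential limit $(\lambda,t)\ne0$. By Lemma 2 this pair satisfies (5). This contradicts $(\sigma,\theta)\notin\Lambda$. ∎

Define the *index* of a continuous map from an oriented $(2k-1)$-sphere to $\mathcal E\setminus\Lambda$ to be the degree of $w_\eta/|w_\eta|$ on it, for small $\eta$. By Lemma 3 the index is well defined and homotopy invariant. It sums to zero over the boundary spheres of a punctured ball mapped into $\mathcal E\setminus\Lambda$.

Let $\Lambda_1,\Lambda_2,\dots$ be the irreducible components of $\Lambda$ of codimension exactly $k$. Take a small complex $k$-disc transverse to $\Lambda_i$ at a smooth point of $\Lambda$, and let $\kappa_i\in\mathbb Z$ be the index of its boundary. Such points form a connected subset of $\Lambda_i$, so $\kappa_i$ does not depend on the choice.

**Lemma 4.** $\sum_i|\kappa_i|\deg\Lambda_i\le(2K^7)^{2k}$.

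*Proof.* A generic complex affine $k$-plane meets each $\Lambda_i$ transversally in $\deg\Lambda_i$ points, all of them smooth points of $\Lambda$. Take small disjoint balls about these points in the plane, and then take $\eta$ small.

The restriction of $\widetilde w_\eta$ to the plane is a real polynomial map $\mathbb R^{2k}\to\mathbb R^{2k}$. A sufficiently small regular value has at least $|\kappa_i|$ preimages in each ball centred on $\Lambda_i$. These preimages are nondegenerate, so (4) and Bézout's theorem bound their total number by $(2K^7)^{2k}$. ∎

## 5. Pulling the cycle back

Return to the data of Theorem B. Choose constant vector fields $\xi_{q+1},\dots,\xi_k$, and let $X\subset X_0$ be the Zariski open set where $\xi_1,\dots,\xi_k$ form a frame. Any given point of $X_0$ lies in $X$ for a suitable choice. Use the frame to identify $T^*X$ with $X\times(\mathbb C^k)^*\subset\mathbb C^{2k}$. Let $\Theta$ be the canonical holomorphic 1-form on $T^*X$.

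Let $\mathcal P$ be the space of polynomial maps $p:\mathbb C^k\to\mathbb C^q$ of degree at most $K+1$. Define $\sigma_p:X\to S$ by
$$\sigma_\alpha=\xi^\alpha(F+p),\qquad\sigma_{l,\alpha}=\xi_l\xi^\alpha(F+p),$$
where $\xi^\alpha=\xi_1^{\alpha_1}\cdots\xi_q^{\alpha_q}$. Only derivatives of $F$ occur, so $\sigma_p$ is a regular algebraic map. Put
$$\Sigma_p:T^*X\to\mathcal E,\qquad\Sigma_p(x,\theta)=(\sigma_p(x),\theta).$$

For a $k$-cycle $C$ in $\mathbb C^k\times(\mathbb C^k)^*$, let $\delta_j(C)$ be its intersection number with a generic product of an affine $j$-plane and an affine $(k-j)$-plane. Put $D=4Kd$.

**Lemma 5.** For generic $p\in\mathcal P$, the following hold.

1. $\Sigma_p^{-1}(\Lambda)$ is the union of the sets $\Sigma_p^{-1}(\Lambda_i)$. It has pure dimension $k$ and is invariant under scaling of $\theta$. The form $\Theta$ vanishes on its smooth part.
2. A generic point of each component of $\Sigma_p^{-1}(\Lambda_i)$ maps to a smooth point of $\Lambda$, and $\Sigma_p$ is transverse to $\Lambda_i$ there.
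3. The reduced closure $Z_{i,p}\subset\mathbb C^{2k}$ of $\Sigma_p^{-1}(\Lambda_i)$ satisfies
$$\deg Z_{i,p}\le D^k\deg\Lambda_i,\qquad\delta_j(Z_{i,p})\le D^j\deg\Lambda_i .$$

*Proof.* At each $x\in X$, the operators defining $\sigma_p$ have order at most $K+1$. Their principal symbols are distinct monomials in $\xi_1(x),\dots,\xi_k(x)$. Hence $p\mapsto\sigma_p(x)$ is affine and surjective, and $(p,x,\theta)\mapsto\Sigma_p(x,\theta)$ is a submersion.

By generic smoothness, a generic $\Sigma_p$ is transverse to any prescribed finite family of smooth locally closed subvarieties of $\mathcal E$. In particular, the preimage of a prescribed irreducible variety is empty or has the same pure codimension. Applying this to $\Lambda_i$ and to the components of $\Lambda_i\cap\operatorname{Sing}\Lambda$ gives part 2. It also shows that $\Sigma_p^{-1}(\Lambda^\circ)$ is dense in $\Sigma_p^{-1}(\Lambda)$, since $\Lambda^\circ$ contains a dense open subset of every component of $\Lambda$.

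Similarly, for generic $p$ the map $j_p=a\circ\sigma_p:X\to J$ is transverse to every piece $Y$. Because $\xi_1,\dots,\xi_q$ commute, its differential in our frame is $\Pi_{\sigma_p(x)}$. Transversality forces $t\ne0$ in (5). Therefore $\Sigma_p^{-1}(\Lambda^\circ)$ is exactly the union of the conormal bundles of the smooth varieties $j_p^{-1}(Y)$.

Conormal bundles have dimension $k$, are invariant under scaling, and annihilate $\Theta$. By the preceding paragraph, the components of $\Sigma_p^{-1}(\Lambda)$ can then come only from components of $\Lambda$ of codimension $k$. This proves part 1.

For part 3, the components of $\xi_l(F+p)$ have the form $P/h^2$ with $\deg P\le2d+K$. Each further $\xi_l$ raises the exponent of $h$ by $2$ and the degree of the numerator by at most $2d$. So $x\mapsto(x,\sigma_p(x))$ is given, in homogeneous coordinates, by polynomials of degree at most
$$2(K+1)d+K\le D .$$
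Its image has degree at most $D^k$, and the image of an affine $j$-plane has degree at most $D^j$.

Apply (F2) to $\operatorname{graph}(\sigma_p)\times(\mathbb C^k)^*$ and $\mathbb C^k\times\Lambda_i$, and then project linearly to the coordinates $(x,\theta)$. This gives the first bound. Restricting $x$ to a $j$-plane and $\theta$ to a $(k-j)$-plane gives the second. ∎

Choose generic $p_\nu\to0$. By (F3) we may assume that, for each $i$, the cycles $Z_{i,p_\nu}$ converge to an effective $k$-cycle $Z_i$. Isolated intersections with $Z_i$ persist in the approximating cycles, so $Z_i$ satisfies the bounds of Lemma 5(3). Put
$$C=\sum_i|\kappa_i|\,Z_i .$$
By Lemma 4,
$$\deg C\le(2K^7)^{2k}D^k=(16K^{15}d)^k,\qquad\delta_j(C)\le(2K^7)^{2k}D^j.\tag{6}$$

Let $Z$ be the union of the supports of all the $Z_i$, including those with $\kappa_i=0$. It is invariant under scaling of $\theta$.

The identity of currents $[Z_{i,p_\nu}]\wedge\Theta=0$ on $T^*X$ passes to the limit. So $\Theta$ vanishes on the smooth part of $Z\cap T^*X$, and hence on a resolution of it. A holomorphic arc lifts to the resolution after a ramified change of parameter, and a real analytic arc can be complexified. Thus
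$$\Theta\ \text{ vanishes along every holomorphic or real analytic arc in } Z\cap T^*X.\tag{7}$$

## 6. Proof of Theorem B(1)

By (6), it suffices to prove the following.

**Proposition 6.** If $x_0\in X$ and $\mu(x_0)<\infty$, then $\mu(x_0)\le\operatorname{mult}_{(x_0,0)}C$.

*Proof.* Choose affine coordinates with $x_0=0$ and $\xi_l(0)=\partial/\partial x_l$. Let $H_{q+1},\dots,H_k$ be local holomorphic first integrals of the foliation, vanishing at $0$ and with independent differentials. Put
$$\Psi=(F,H),\qquad\Psi_\nu=(F+p_\nu,H).$$
Then $\Psi$ has an isolated zero at $0$, of multiplicity $\mu=\mu(x_0)$. In the frame $\xi$ we have
$$d\Psi_\nu(x)=U(x)\,A_{\sigma_{p_\nu}(x)},\qquad U=\operatorname{diag}\bigl(I_q,\ (\xi_lH_i)_{i,l>q}\bigr),\tag{8}$$
and $U$ is invertible near $0$.

**Step 1: a homotopy that avoids $Z$.** For $t\in[0,1]$, consider the $(1,0)$-form
$$\theta_t=(1-t)\,\partial|x|^2+t\,\partial|\Psi|^2 .$$
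We claim that there is $\varepsilon>0$ such that $(x,\theta_t(x))\notin Z$ for $0<|x|\le\varepsilon$ and all $t\in[0,1]$.

Otherwise, curve selection gives a real analytic arc $(x(u),t(u))$ with $x(0)=0$. For $u>0$ it satisfies $x(u)\ne0$, $t(u)\in[0,1]$ and $(x,\theta_t(x))\in Z$. Taking real parts in (7), we get
$$(1-t(u))\,\frac{d}{du}|x(u)|^2+t(u)\,\frac{d}{du}|\Psi(x(u))|^2=0 .$$
Both $|x(u)|^2$ and $|\Psi(x(u))|^2$ are analytic, vanish at $u=0$, and are positive for small $u>0$. For the second function this uses that the zero of $\Psi$ is isolated. So both derivatives are positive for small $u>0$, a contradiction.

Fix such an $\varepsilon$, small enough that the ball $\mathbb B=\{|x|\le\varepsilon\}$ lies in $X$, that $U$ is invertible on $\mathbb B$, and that $0$ is the only zero of $\Psi$ in $\mathbb B$. Define $\phi:\mathbb B\to T^*X$ by $\phi(x)=(x,\partial|x|^2)$. Write $\phi\cdot Z_i$ for the oriented intersection number.

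**Step 2: the index formula.** We show that
$$\mu=\sum_i\kappa_i\,(\phi\cdot Z_i).\tag{9}$$

Define $\theta_t^\nu$ like $\theta_t$, with $\Psi_\nu$ in place of $\Psi$. Fix a large $\nu$. By (F1), $\Psi_\nu$ has degree $\mu$ on $\partial\mathbb B$. By Step 1 and the convergence of supports, the maps
$$\partial\mathbb B\ni x\longmapsto\Sigma_{p_\nu}\bigl(x,\theta^\nu_t(x)\bigr),\qquad0\le t\le1,$$
avoid $\Lambda$. They therefore have the same index.

At $t=1$, let $v$ be the vector used to define $w_\eta$. By (8),
$$\langle Uw_\eta,\Psi_\nu\rangle=\langle d\Psi_\nu(v),\Psi_\nu\rangle=\theta_1^\nu(v)=g_\eta(v,v)>0 .$$
So the linear homotopy from $Uw_\eta$ to $\Psi_\nu$ has no zeros on $\partial\mathbb B$. Multiplication by $U$ does not change the degree, because $U$ is invertible on the whole ball. Hence the index is $\mu$.

At $t=0$, the map is $\Sigma_{p_\nu}\circ\phi|_{\partial\mathbb B}$. Perturb $\phi$ in the interior of $\mathbb B$ so that it meets $\Sigma_{p_\nu}^{-1}(\Lambda)$ transversally, and only at the generic points of Lemma 5(2). A small sphere around an intersection point on $Z_{i,p_\nu}$ has index $\pm\kappa_i$, according to the sign of the intersection. Hence the index is $\sum_i\kappa_i(\phi\cdot Z_{i,p_\nu})$. Letting $\nu\to\infty$ and using (F3) proves (9).

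**Step 3: the local estimate.** We show that
$$|\phi\cdot Z_i|\le\operatorname{mult}_{(0,0)}Z_i.\tag{10}$$

Let $Z_i'$ be the tangent cone of $Z_i$ at the origin. Every line in it is spanned by the leading coefficient $(x',\theta')$ of a holomorphic arc $u^e(x',\theta')+O(u^{e+1})$ in $Z$. In our coordinates, $\Theta=\sum_l\theta_l\,(dx_l+O(|x|))$. The coefficient of $u^{2e-1}$ in (7) then gives $\sum_l\theta'_lx'_l=0$. So $Z_i'$ lies in the quadric cone
$$Q=\Bigl\{\sum_l\theta_lx_l=0\Bigr\}\subset\mathbb C^{2k}.$$

The real $2k$-plane $V=\{\theta=\bar x\}$ meets $Q$ only at the origin. By Step 1, $\phi\cdot Z_i$ does not change when $\varepsilon$ decreases. Dilate by $1/\varepsilon$ and let $\varepsilon\to0$. The disc $\phi$ tends to a disc in $V$, and $Z_i$ tends to $Z_i'$ by (F4). Hence $\phi\cdot Z_i=V\cdot Z_i'$.

The number $V\cdot Z_i'$ is the linking number of the traces of $V$ and $Z_i'$ on the unit sphere of $\mathbb C^{2k}$. It depends only on the homology class of the second trace inside the trace of $Q$. It therefore depends only, and linearly, on the class of $\mathbb PZ_i'$ in $H_{2k-2}(\mathbb PQ)$.

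Now $\mathbb PQ$ is a smooth quadric of dimension $2k-2$. This homology group has a basis $[\mathbb PL_1],[\mathbb PL_2]$, where $L_1,L_2\subset Q$ are linear $k$-planes from the two rulings. Write
$$[\mathbb PZ_i']=b_1[\mathbb PL_1]+b_2[\mathbb PL_2].$$
The numbers $b_1,b_2$ are, in some order, the intersection numbers of the effective cycle $\mathbb PZ_i'$ with general members of the two rulings. So they are nonnegative, and $b_1+b_2=\deg Z_i'$.

Each of $L_1,L_2$ is complementary to $V$, so its intersection number with $V$ is $\pm1$. Therefore
$$|V\cdot Z_i'|\le b_1+b_2=\operatorname{mult}_{(0,0)}Z_i .$$
This proves (10). Together, (9) and (10) prove the proposition. ∎

This completes the proofs of Theorem B(1) and Theorem A.

## 7. Proof of Theorem B(2)

The cycle $C$ does not depend on the point $x_0\in X$. We convert it into cycles on $\mathbb C^k$.

Let $\overline C$ be the closure of $C$ in $\mathbb C^k\times\mathbb P^k$. For $L$ in a dense Zariski open set of linear subspaces of codimension $j$ in $\mathbb P^k$, the intersection $\overline C\cdot(\mathbb C^k\times L)$ is proper and has no component at infinity. Let $\Gamma_j(L)$ be its pushforward to $\mathbb C^k$. This is an effective cycle of codimension $j$ and degree $\delta_j(C)$, and it depends continuously on $L$. Fix one such subspace $L^{(j)}$ for each $j$.

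Let $x\in X$, and let $C'$ be the tangent cone of $C$ at $(x,0)$. We claim that
$$\delta_j(C')\le\operatorname{mult}_x\Gamma_j(L^{(j)}).\tag{11}$$

Since $C$ is invariant under scaling of $\theta$, the cone $C'$ is also the limit, as $\varepsilon\to0$, of the images of $C$ under $(y,\theta)\mapsto((y-x)/\varepsilon,\theta)$. Take a generic $L$ and a generic affine $j$-plane $P$. The product $P\times L$ meets $C'$ in $\delta_j(C')$ points, counted with multiplicity. These persist as isolated points of $C\cap((x+\varepsilon P)\times L)$, whose projections tend to $x$.

By the projection formula, $x+\varepsilon P$ meets $\Gamma_j(L)$ at least $\delta_j(C')$ times near $x$. As the direction of $P$ is generic, this local intersection number is $\operatorname{mult}_x\Gamma_j(L)$. Letting $L\to L^{(j)}$ and using upper semicontinuity of multiplicity proves (11).

Affine linear functions of $(y,\theta)$ are sections of $\mathcal O(1,1)$ on $\mathbb P^k\times\mathbb P^k$. So Bézout's theorem gives $\deg C'\le\sum_j\binom kj\delta_j(C')$. Combining this with Proposition 6 and (11), we obtain
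$$\mu(x)\le\deg C'\le\sum_{j=0}^k\binom kj\operatorname{mult}_x\Gamma_j(L^{(j)})$$
for all $x\in X$ with $\mu(x)<\infty$.

Finally, $K$ choices of the constant fields $\xi_{q+1},\dots,\xi_k$ suffice for the corresponding sets $X$ to cover $X_0$. Indeed, each new generic choice lowers the dimension of the uncovered set. Let $\Gamma^j$ be the sum of the cycles $\binom kj\Gamma_j(L^{(j)})$ over these choices. By (6) and $K\le2^k$,
$$\deg\Gamma^j\le K\,2^k\,(2K^7)^{2k}(4Kd)^j\le(64K^{15})^k\,d^{\,j}.$$
This proves Theorem B(2). ∎
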